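# Critical regularity in the KAM theorem for symplectic twist maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how smooth a small perturbation of the integrable twist map of $\mathbb T^n\times\mathbb R^n$ must be for invariant tori to fill a set of positive measure. In terms of the generating function, the classical theory requires more than $2n+2$ derivatives, and the known counterexamples need fewer than $n+2$. We prove that the threshold is $3n/2+2$. Above it, most tori survive. At the threshold, the tori of a residual set of perturbations have measure zero. In particular, Moser's twist theorem holds for area-preserving maps of class $C^{5/2+\varepsilon}$.

**MSC2020:** 37J40 (37E40, 37J51, 70H08).

**Key words:** KAM theorem, converse KAM, Hölder regularity, resonance, large sieve, Baire category.

## 1. Introduction

Let $n\ge1$ and $\mathbb T^n=\mathbb R^n/\mathbb Z^n$. We consider generating functions
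$$h(x,x')=\tfrac12|x'-x|^2+V(x,x'),\qquad V(x+m,x'+m)=V(x,x')\quad\forall m\in\mathbb Z^n .$$
If $V$ is small in $C^2$, the relations $y=-\partial_xh$, $y'=\partial_{x'}h$ define an exact symplectic map $f_V$ of $\mathbb T^n\times\mathbb R^n$, with one derivative fewer than $V$. If $V$ depends only on $x$, no smallness is needed, and $f_V$ is the generalized standard map
$$y'=y+\nabla V(x),\qquad x'=x+y'. \tag{1.1}$$

For $V=0$ the phase space is foliated by invariant tori. For which $s$ does smallness of $V$ in $C^s$ guarantee that invariant tori still fill a set of positive measure?

*A prescribed torus.* If the frequency is chosen before the perturbation, the optimal exponent is $2n+2$. For Hamiltonian flows with $d=n+1$ degrees of freedom, where the higher-dimensional results are usually stated, it reads $2d$. Persistence above this exponent comes from the work of Moser [13], Herman [7] and Salamon [16]. Destruction below it is due to Herman [7] and to Cheng and Wang [4].

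*The set of all tori.* Positive measure in finite differentiability was proved by Pöschel [14]. Bounemoura [3] and Koudjinan [10] lowered the requirement to $s>2d$. In the opposite direction, after Takens [18], Herman [7, 8] destroyed all invariant Lagrangian graphs for $s<n+2$. To our knowledge, the range between these two exponents has remained open. (For sharp thresholds in a different regime, that of Duffing-type equations, see [19].)

We show that the answer is the midpoint
$$s_*:=\frac{3n}{2}+2,$$
and that the critical case falls on the negative side.

*Overview of the technique.* The counterexample follows a strategy of Ghisi and Gobbino [6] for wave equations with a time-dependent speed. They activate a resonance by a high-frequency modification of an arbitrary smooth coefficient. The Hölder norm of the result is controlled by the larger of the two norms, rather than by their sum. Baire's theorem then replaces an infinite iteration, and this is what allows them to reach a critical exponent.

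Here the oscillator is the Jacobi equation along an orbit, whose coefficient is $D^2V(x_t)$. There are two new difficulties: the orbit depends on the perturbation, and a single perturbation must activate a set of orbits of definite measure. We use a random potential, together with a change of the random parameters that fixes the orbit and lowers the Hessians along it. The information we need about the background comes from Hopf's Riccati method [9, 2].

The positive result rests on a large sieve inequality, in the spirit of [12]. The Fourier coefficients of a fixed perturbation, restricted to the torus of frequency $\omega$, cannot concentrate on the small divisors of $\omega$ for most $\omega$. The tori are deformed and depend roughly on $\omega$, so we prove this by almost orthogonality and induction on time scales. The rest is Kolmogorov's iteration in Lagrangian form (compare [17]), combined with Moser's analytic smoothing.

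*Structure of the paper.* Section 2 fixes the setting, Section 3 states the two theorems, and Section 4 proves them. The appendix explains the value of $s_*$ heuristically.

## 2. Notation and previous work

*Functional spaces.* Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $\Pi_Q$ be the Fourier multiplier $\chi(\xi/Q)$, and set
$$\|V\|_s:=\max\Big\{\|\Pi_1V\|_\infty,\ \sup_{j\ge1}2^{js}\|(\Pi_{2^j}-\Pi_{2^{j-1}})V\|_\infty\Big\}.$$
This is equivalent to the $C^s$ norm for non-integer $s$, and to the Zygmund norm for integer $s$. The ball
$$\mathcal V(H):=\{V:\mathbb T^n\to\mathbb R\ :\ \|V\|_{s_*}\le H\}$$
is compact for the uniform distance, and convergence in it implies $C^2$ convergence.

*Minimizing orbits.* A *Lagrangian graph* is a set $\{y=\nabla S(x)\}$, where $S\in C^1$ is linear plus periodic. An orbit of (1.1) is *minimizing* if every finite segment of its lift $(x_t)_{t\in\mathbb Z}$ minimizes $\sum h(x_t,x_{t+1})$ with fixed endpoints. We recall four classical facts [1, 11].

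- **(M1)** Orbits on an invariant Lagrangian graph are minimizing. Indeed, $h(x,x')+S(x)-S(x')$ is minimized in $x$ exactly at the predecessor of $x'$ on the graph, and the minimum has zero gradient in $x'$.
- **(M2)** Two minimizing sequences that agree at two times coincide. To see this, splice them and use the Euler–Lagrange equation.
- **(M3)** Any two increments $x_{t+1}-x_t$ of a minimizing sequence differ by at most $1$ in each coordinate. Otherwise, translating the segment between them by a unit integer vector lowers the action.
- **(M4)** Along a minimizing orbit, the form
$$\mathcal H_T(e)=\sum|e_{t+1}-e_t|^2+\sum D^2V(x_t)e_t\cdot e_t$$
is positive definite on sequences supported in $0<t<T$.

Minimality is unaffected by integer shifts of $y$. We therefore regard the union $\mathcal M(V)$ of the minimizing orbits of (1.1) as a compact invariant subset of $\mathbb T^{2n}$, and we call $\mu(V)$ its measure. The set $\{(V,z):z\in\mathcal M(V)\}$ is closed, so $\mu$ is upper semicontinuous on $\mathcal V(H)$.

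*Small divisors.* For a real number, $\|\cdot\|$ denotes the distance to $\mathbb Z$. A vector $\omega$ is *Diophantine* if $\|k\cdot\omega\|\ge\gamma|k|^{-\tau}$ for all $k\in\mathbb Z^n\setminus\{0\}$. The numbers $k\cdot\omega$ with $|k|\le K$ are then $\gamma(2K)^{-\tau}$-separated modulo $1$. Hence
$$\#\{0<|k|\le K:\|k\cdot\omega\|\le 1/N\}\le \frac{CK^\tau}{N},\qquad \sum_{0<|k|\le K}\|k\cdot\omega\|^{-2}\le CK^{2\tau}. \tag{2.1}$$
Let $|\cdot|_\rho$ be the supremum norm on $|\operatorname{Im}\theta|<\rho$, and let a bar denote the mean. Parseval's identity and (2.1) give Rüssmann's estimate [15]: the mean-zero solution of $\Gamma(\theta+\omega)-\Gamma(\theta)=A(\theta)-\bar A$ satisfies
$$|\Gamma|_{\rho-\sigma}\le C\sigma^{-\tau}|A|_\rho . \tag{2.2}$$

*Previous results.* We record for comparison the two classical statements for $n=1$. Neither is used below.

**Theorem A** (see [7]). *Let $n=1$, and let $\omega$ be of constant type. If $s>4$, every $V$ that is small enough in $C^s$ admits an invariant circle with rotation number $\omega$. If $s<4$, this fails for suitable arbitrarily small $V$.*

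**Theorem B** (see [7]). *Let $n=1$ and $s<3$. There are potentials, arbitrarily small in $C^s$, for which (1.1) has no homotopically nontrivial invariant circle.*

## 3. Statement of the results

The first result concerns the critical exponent.

**Theorem 3.1** (Generic destruction at critical regularity). *For every $n\ge1$ and $H>0$, the set of $V\in\mathcal V(H)$ with $\mu(V)=0$ is residual in $\mathcal V(H)$. For these potentials, the union of all invariant Lagrangian graphs of (1.1) has measure zero.*

The second result shows that any additional Hölder regularity restores the KAM theorem, for perturbations depending on both variables.

**Theorem 3.2** (Persistence above critical regularity). *Let $n\ge1$, $s>s_*$ and $\eta\in(0,1)$. There is $\varepsilon_0>0$ with the following property. If $V=V(x,x')$ satisfies $\|V\|_s\le\varepsilon_0$, then there is a Borel set $\Omega\subseteq[0,1]^n$ with $|\Omega|\ge1-\eta$ such that:*

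- *for each $\omega\in\Omega$, the map $f_V$ has an invariant Lagrangian graph $y=g_\omega(x)$ of class $C^1$, on which it is $C^1$ conjugate to the translation by $\omega$;*
- *for all $x$ and all $\omega,\omega'\in\Omega$,*
$$|g_\omega(x)-\omega|\le\eta,\qquad |g_\omega(x)-g_{\omega'}(x)-(\omega-\omega')|\le\eta|\omega-\omega'|.$$

*In particular, these graphs fill a set of measure at least $(1-\eta)^{n+1}$.*

**Remark 3.3.** The set $\Omega$ depends on $V$, as Theorem A shows it must. For $n=1$, the critical class for the map is $C^{5/2}$. Between $C^{5/2}$ and $C^3$, any given circle can be destroyed, yet every small perturbation preserves most circles.

**Remark 3.4.** Since $H$ is arbitrary, Theorem 3.1 gives arbitrarily small counterexamples in $C^s$ for every $s<s_*$, and in $C^{s_*}$ when $n$ is odd. It does not exclude the survival of a null set of tori.

## 4. Proofs

### 4.1 The norm of a sum

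The following is the dyadic version of [6, Lemma 4.1].

**Lemma 4.1.** *Trigonometric polynomials $V_0$ with $\|V_0\|_{s_*}<H$ are dense in $\mathcal V(H)$. Given such a $V_0$, we have $V_0+W\in\mathcal V(H)$ for every $W\in\mathcal V(H)$ with $\|W\|_\infty$ small enough.*

*Proof.* For density, multiply Fejér means by a constant slightly less than $1$. For the second claim, only finitely many dyadic blocks of $V_0$ are nonzero, and the corresponding blocks of $W$ are $O(\|W\|_\infty)$. ∎

### 4.2 Jacobi fields along minimizing orbits

Write $f$ for the map (1.1), and $f^tz=(x_t,y_t)$. The matrix $J_t(z)=\partial x_t/\partial y_0$ solves
$$J_{t+1}+J_{t-1}=(2+D^2V(x_t))J_t,\qquad J_0=0,\quad J_1=I. \tag{4.1}$$
On $\mathcal M(V)$, block elimination gives $\det J_t=\det\mathcal H_t>0$. We show that positive measure alone forces $\det J_t$ to be typically of order $t^n$, as in the integrable case.

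**Lemma 4.2.** *Let $V\in\mathcal V(H)$ with $\mu(V)\ge m>0$, and let $\langle\cdot\rangle$ denote the average over $\mathcal M(V)$. There are positive measurable functions $u_1\ge u_2\ge\cdots$ on $\mathcal M(V)$ such that*
$$\langle\det J_t\rangle\le Ct^n,\qquad \langle u_t\rangle\le \frac Ct,\qquad \det J_t(z)\ge\big[u_t(z)\,u_t(f^tz)\big]^{-n/2},$$
*where $C$ depends only on $n,H,m$.*

*Proof.* Fix $x_0$. By (M2) and (M3), the map $y_0\mapsto x_t$ is injective on the minimizing data in $[0,1)^n$, and takes values in a ball of radius $Ct$. The area formula gives the first bound.

Let $A_t(z)$ be the Schur complement, at time $0$, of the second variation on the times $-t<i\le0$. These matrices are symmetric, positive and nonincreasing in $t$. They satisfy
$$J_{t+1}(z)=A_t(f^tz)J_t(z),\qquad A_{t+1}(fz)+A_t(z)^{-1}=2+D^2V(x_1).$$
Thus $A_t$ and $A_t^{-1}$ are uniformly bounded. Let $A=\lim A_t$, and define
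$$\Xi_0=I,\qquad \Xi_{t+1}=A(f^tz)\,\Xi_t,\qquad R_t=\sum_{i=0}^{t-1}\big(\Xi_i^{\mathsf T}A(f^iz)\,\Xi_i\big)^{-1}.$$
Substitution in (4.1) shows that $J_t=\Xi_tR_t$. Setting $P_t=A_t-A$, we obtain
$$P_t(f^tz)=(\Xi_tR_t\Xi_t^{\mathsf T})^{-1},\qquad A(z)R_{t+1}(z)A(z)=R_t(fz)+A(z). \tag{4.2}$$
In particular, $(\det J_t)^{-2}=\det R_t(z)^{-1}\det P_t(f^tz)$. So the third bound holds with the nonincreasing sequence
$$u_t:=\operatorname{tr}R_t^{-1}+\operatorname{tr}P_t .$$

Now set $D(t)=\langle\log\det J_t\rangle$ and $\ell=\langle\log\det A\rangle$. By concavity of $\log\det$ and invariance of the measure,
$$D(t)\ge \ell t+n\log t-\frac1t\sum_{i<t}(2i+1)\ell=n\log t .$$
By Jensen's inequality, $D(t)\le n\log t+C$. The increments $D(t+1)-D(t)=\langle\log\det A_t\rangle$ decrease to $\ell$. Hence $\ell=0$, and comparing $D(t)$ with $D(\lceil t/2\rceil)$ gives $D(t+1)-D(t)\le C/t$.

By (4.2), this increment equals both
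$$\langle\log\det(I+A^{-1}P_t)\rangle\quad\text{and}\quad\langle\log\det(I+R_t^{-1}(A\circ f^{-1}))\rangle .$$
The positive matrices $A^{\pm1}$, $P_t$ and $R_t^{-1}$ are uniformly bounded. These averages therefore dominate $c\langle\operatorname{tr}P_t\rangle$ and $c\langle\operatorname{tr}R_t^{-1}\rangle$ respectively, which proves the second bound. ∎

### 4.3 The basic ingredient

**Proposition 4.3** (Activation of a definite fraction of orbits). *For all $H,m>0$ there is $c_*>0$ with the following property. Let $\mathcal U\subseteq\mathcal V(H)$ be nonempty and open, and let $O\subseteq\mathbb T^{2n}$ be measurable. Assume that $\mu(V)\ge m$ and $\mathcal M(V)\subseteq O$ for every $V\in\mathcal U$. Then $\mu(V)\le|O|-c_*$ for some $V\in\mathcal U$.*

*Proof.* All constants depend only on $n,H,m$.

*The random potential.* Set $\zeta=m/200$. Choose $\varphi\in C_c^\infty((-\frac12,\frac12)^n)$ equal to $1$ near a closed *inner cube* of volume at least $1-\zeta$. Choose $\psi\in C_c^\infty((-1,1)^{n+1})$, with $0\le\psi\le1$, equal to $1$ near a compact *core* of relative volume at least $1-\zeta$.

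Divide $\mathbb T^n$ into $Q^n$ cells of side $1/Q$. In the cell $\nu$, with center $x^\nu$, put $w=Q(x-x^\nu)$ and
$$W_a(x)=b_0Q^{-s_*}\varphi(w)\big(\alpha_\nu\cdot w+\tfrac12\lambda_\nu|w|^2\big).$$
The parameters $a_\nu=(\alpha_\nu,\lambda_\nu)$ are independent and uniform in $[-1,1]^{n+1}$. Since $|D^kW_a|\le C_kb_0Q^{k-s_*}$, we can fix $b_0>0$ so that $W_a\in\mathcal V(H)$ for all $a$ and $Q$.

Take $V_0\in\mathcal U$ as in Lemma 4.1. For large $Q$, every $V_a=V_0+W_a$ lies in $\mathcal U$. We equip the pairs $(z,a)$ with the product probability measure.

*Most visited cells are visited only once.* Let $T=\lfloor\delta Q^n\rfloor$, and fix $a$. Call $z\in\mathcal M(V_a)$ *regular* if
$$u_t(z)\le Kt^{-1}(T/t)^{1/(2n)}\qquad\text{for }1\le t\le T .$$
By Markov's inequality at dyadic times and monotonicity, irregular points have relative measure at most $C/K$. If $z$ and $f^tz$ are regular, then
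$$\det J_t(z)\ge K^{-n}t^n(t/T)^{1/2}. \tag{4.3}$$

The lifts of a given cell occupy volume $O(t^nQ^{-n})$ in a ball of radius $Ct$. By the area formula, the set where $z$ and $f^tz$ are regular and lie over the same cell has measure at most $CK^nQ^{-n}(T/t)^{1/2}$. The sum over $t\le T$ is at most $CK^n\delta$.

Call a time $t\in[0,T)$ *isolated* if no other time in this interval visits the cell of $x_t$. A regular time that is not isolated either shares its cell with another regular time, or is the only regular time in a cell visited at an irregular time. The average proportion of times that are irregular or not isolated is therefore at most $C/K+CK^n\delta$.

Call $t$ *good* if it is regular and isolated, $x_t$ lies in the inner cube of its cell, and the parameter of that cell lies in the core. By invariance of Lebesgue measure, for each $t$ the last two conditions fail on a set of pairs of measure at most $2\zeta$.

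Choose $K$ large and then $\delta$ small. Markov's inequality yields a set $\mathcal A$ of pairs $(z,a)$, of measure at least $m/2$, on which:

- $z\in\mathcal M(V_a)$, and both $z$ and $f^Tz$ are regular;
- $\det J_T(z)\le KT^n$;
- all but at most $T/10$ times are good.

*The second variation is almost degenerate.* Fix $(z,a)\in\mathcal A$, and let $G=\mathcal H_T^{-1}$. For $i\le j$ its blocks satisfy $G(i,j)=J_iJ_j^{-1}G(j,j)$. Jacobi's complementary minor formula gives
$$\det G(i,j)=\frac{\det J_i(z)\,\det J_{T-j}(f^jz)}{\det J_T(z)} .$$
Let $i\in[T/4,T/2)$ and $j\in[T/2,3T/4)$ be good. Then (4.3) implies $|G(i,j)|\ge cT$. There are at least $T/8$ choices of each index, and the matrix formed by these blocks has rank at most $n$. Its operator norm is therefore at least $c_1T^2$. Consequently,
$$\mathcal H_T(e)-\frac{2}{c_1T^2}\sum_{t\text{ good}}|e_t|^2\quad\text{takes negative values.} \tag{4.4}$$

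*Moving the parameters without moving the orbit.* Define $\kappa$ by
$$b_0Q^{2-s_*}\kappa=\frac{2}{c_1T^2}.$$
The value of $s_*$ gives exactly $\kappa\le CQ^{-n/2}$.

For $w$ in the inner cube, let $\phi_w$ be the time-$\kappa$ map of the vector field $\psi(\alpha,\lambda)\,(w,-1)$. It preserves the parameter cube and the quantity $\alpha+\lambda w$, and its Jacobian is $1+O(\kappa)$. It never increases $\lambda$, and for large $Q$ it decreases $\lambda$ by exactly $\kappa$ on the core.

For each cell $\nu$ we define a transformation $\Phi_\nu$ of all pairs $(z,a)$. If exactly one of $x_0,\dots,x_{T-1}$ lies in $\nu$, at a point $w$ of the inner cube, we replace $a_\nu$ by $\phi_w(a_\nu)$. Otherwise we do nothing. The gradient of the potential at the visited point is unchanged, so $x_0,\dots,x_T$ are unchanged.

Fix $z$ and the parameters of the other cells. The position of the first visit to $\nu$ does not depend on $a_\nu$. Moreover, the set of $a_\nu$ for which there is no second visit is invariant under $\phi_w$. By Fubini's theorem, $\Phi_\nu$ is a bijection with a Jacobian $r_\nu=1+O(\kappa)$. The function $r_\nu$ is invariant under every $\Phi_{\nu'}$ with $\nu'\ne\nu$. Hence the composition $\Phi$ of all these maps has Jacobian $r=\prod_\nu r_\nu$.

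If $F\ge0$ is invariant under $\Phi_\nu$, then $\int Fr_\nu=\int F$. Since $r_\nu^{-1}\le2-r_\nu+C\kappa^2$, it follows that $\int Fr_\nu^{-1}\le(1+C\kappa^2)\int F$. Removing one cell at a time gives
$$\int r^{-1}\le(1+C\kappa^2)^{Q^n}\le C .$$
By the Cauchy–Schwarz inequality,
$$|\Phi(\mathcal A)|=\int_{\mathcal A}r\ge\frac{|\mathcal A|^2}{C}\ge c_*>0 .$$

*Conclusion.* If $(z,a')\in\Phi(\mathcal A)$, then $z\in O$. By (4.4) and (M4), $z\notin\mathcal M(V_{a'})$. The average of $|O|-\mu(V_a)$ over $a$ is therefore at least $c_*$. ∎

### 4.4 Proof of Theorem 3.1

The sets $\mathcal C_k=\{V\in\mathcal V(H):\mu(V)\ge1/k\}$ are closed. Suppose that one of them contains a nonempty open set $\mathcal U_0$, and let $c_*$ correspond to $m=1/k$.

Choose $V_1\in\mathcal U_0$ and an open set $O\supseteq\mathcal M(V_1)$ with
$$|O|<\inf_{\mathcal U_0}\mu+c_* .$$
On a neighborhood $\mathcal U\subseteq\mathcal U_0$ of $V_1$ we have $\mathcal M(V)\subseteq O$. Proposition 4.3 then gives $V\in\mathcal U$ with $\mu(V)<\inf_{\mathcal U_0}\mu$, which is absurd.

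Each $\mathcal C_k$ is therefore nowhere dense. Baire's theorem and (M1) complete the proof. ∎

### 4.5 Analytic tori

We turn to Theorem 3.2. From now on $\varepsilon>0$ is small, $\tau=n+\varepsilon$, and all frequencies are Diophantine vectors in $[0,1]^n$ with a fixed $\gamma$. We also fix $\eta_1>0$, small in terms of $n$. Constants may depend on these parameters, except that those in $O(\eta_1)$ depend only on $n$.

Let $h=\frac12|x'-x|^2+U$ be real analytic, with $|\nabla U|\le1$ and $|D^2U|\le\eta_1$ for $|\operatorname{Im}x|,|\operatorname{Im}x'|\le2\rho$.

**Definition 4.4.** A *$\rho$-torus* of frequency $\omega$ is a real analytic pair $(X,S)$ on $|\operatorname{Im}\theta|<\rho$ such that $X-\mathrm{id}$ and $\nabla S$ are periodic, $|DX-I|\le\eta_1$, and
$$L(\theta,\theta')=h(X(\theta),X(\theta'))+S(\theta)-S(\theta')$$
has zero gradient on the *diagonal* $\theta'=\theta+\omega$.

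The graph of $g=\nabla(S\circ X^{-1})$ is then invariant, and $X$ conjugates the dynamics on it to the translation by $\omega$. We use the symplectic *normal coordinates*
$$x=X(\theta),\qquad p=DX^{\mathsf T}(y-g(x)),$$
in which the map is generated by $L$.

Put $v=\theta'-\theta-\omega$, and normalize $L$ to vanish on the diagonal. Since $\partial_\theta\partial_{\theta'}L=-I+O(\eta_1)$, integration from the diagonal gives $L=O(|v|^2)$. It also gives the first two of the relations
$$p=v+O(\eta_1|v|),\qquad p'=v+O(\eta_1|v|),\qquad p'-p=O(|v|^2/\rho), \tag{4.5}$$
valid for $|\operatorname{Im}\theta|\le\rho/2$ and $|v|\le\rho/4$. The third is Cauchy's estimate in $\theta$ at fixed $v$.

Iterating (4.5), we find $c_0>0$ with the following property. Complex data with $|\operatorname{Im}\theta|\le\rho/4$ and $|p|\le c_0\rho/N$ have orbits that are defined and holomorphic in the data for $|t|\le N$, with
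$$|p_t|\le2|p|,\qquad|\theta_t-\theta-t\omega-tp|\le10^{-3}|t||p| . \tag{4.6}$$

**Lemma 4.5** (Kolmogorov's iteration). *Let $L$ be real analytic for $|\operatorname{Im}\theta|,|\operatorname{Im}\theta'|<\rho\le1$ and invariant under simultaneous integer translations, with $\partial_\theta\partial_{\theta'}L=-I+O(\eta_1)$. Assume that on the diagonal $L$ is constant and $|\partial_{\theta'}L|\le\beta\le c\rho^{\tau+1}$, with $c$ small. Then there are real analytic $w$ and $S$, with $w$ and $\nabla S$ periodic, such that*
$$L(\theta+w(\theta),\theta'+w(\theta'))+S(\theta)-S(\theta')$$
*has zero gradient on the diagonal, and*
$$|w|_{\rho/2}\le C\beta\rho^{-\tau},\qquad|w(\cdot+\omega)-w|_{\rho/2}+|\nabla S|_{\rho/2}\le C\beta .$$

*Proof.* We describe one step, which reduces the width by $4\sigma$. Assume $L=0$ on the diagonal, and let $B(\theta)$ and $E(\theta)$ be its gradient and Hessian in $\theta'$ there.

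We have $|\partial_{\theta'}L|\le\beta+C|v|$. After a first reduction of the width, Cauchy's estimates give, for $|v|<\sigma/2$,
$$|DB|\le C\beta/\sigma,\qquad|DE|+|\partial^3_{\theta'}L|\le C/\sigma .$$
Since $DB$ is the sum of $E$ and the mixed derivative, $E$ is close to $I$.

Choose a constant vector $b=O(\beta)$ so that $Z=-E^{-1}(B-b)$ has mean zero, and solve $w(\cdot+\omega)-w=Z$. By (2.2), $w=O(\beta\sigma^{-\tau})$. Subtract $b\cdot v$ from $L$, and compose both variables with $\mathrm{id}+w$.

On the new diagonal the old variable $v$ equals $Z$. The new function is therefore $O(\beta^2)$ there. Up to a bounded factor, its gradient in $\theta'$ is
$$(B-b)(\theta+w)+E(\theta+w)Z+O(\beta^2/\sigma)=O(\beta^2\sigma^{-\tau-1}).$$
By (2.2), adding a term $\Gamma(\theta)-\Gamma(\theta')$ with $\nabla\Gamma=O(\beta^2\sigma^{-\tau-1})$ makes it constant on the diagonal again.

Thus $\beta$ is replaced by $C\beta^2\sigma^{-\tau-1}$. With $\sigma_i=2^{-i}\rho/16$, $i\ge0$, the scheme converges quadratically. The derivatives of the successive $w$ have a small sum, so the hypothesis on the mixed derivative persists. Summing the corrections gives the stated bounds. ∎

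**Lemma 4.6** (Nearby tori). *Let $g,g'$ be the graphs of two $\rho$-tori of the same map, with frequencies $\omega,\omega'$. If $\rho$ is small and $P:=\|g-g'\|_\infty\le\rho^{\tau+1+\varepsilon}$, then*
$$g'-g=\omega'-\omega+O(\eta_1|\omega'-\omega|).$$

*Proof.* We may assume $P>0$. Write the second torus, with its own angle $\phi$, as $(\theta(\phi),p(\ph))$ in the normal coordinates of the first. The function $p$ is bounded on a strip of width $c\rho$, and is $O(P)$ for real $\phi$. By the three lines theorem, it is $O(P)$ on a strip of width $\sigma=c\rho/\log(1/P)$.

By (4.5) and (2.2),
$$\|p-\bar p\|_\infty\le CP^2\rho^{-1}\sigma^{-\tau}\le\eta_1P .$$
Averaging the first relation of (4.5) gives $\omega'-\omega=\bar p+O(\eta_1P)$. Since $g'-g=p+O(\eta_1P)$, we obtain $g'-g=\omega'-\omega+O(\eta_1P)$. This also shows that $P\le2|\omega'-\omega|$. ∎

### 4.6 A large sieve on deformed tori

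**Proposition 4.7.** *Let $\rho$ be small. Let $(X_\omega,S_\omega)_{\omega\in\Omega}$ be a Borel family of $\rho$-tori of one map $f$, such that*
$$\tfrac12|\omega-\omega'|\le|g_\omega(x)-g_{\omega'}(x)|\le2|\omega-\omega'| . \tag{4.7}$$
*Let $Q\ge1/\rho$. Let $W(x,x')$ be real and invariant under simultaneous integer translations, with $|W|\le1$ and spectrum in $|\xi|\le2Q$. Denote by $c_k(\omega)$ the Fourier coefficients of $W(X_\omega(\theta),X_\omega(\theta+\omega))$. Then*
$$\bigg\|\sum_{\rho^{-1-\varepsilon}\le|k|\le\rho^{-1-3\varepsilon}}\frac{|k|\,|c_k(\omega)|}{\|k\cdot\omega\|}\bigg\|_{L^2(\Omega)}\le CQ^{1+n/2+C_n\varepsilon},$$
*where $C_n$ depends only on $n$.*

For a single frequency, (2.1) would give $1+n$ in place of $1+n/2$.

*Proof.* Set $K=\rho^{-1-\varepsilon}$ and $K'=\rho^{-1-3\varepsilon}$. It suffices to show that, for $1\le N\le CK'^\tau$,
$$\int_\Omega\ \sum_{|k|\ge K,\ \|k\cdot\omega\|\le1/N}|c_k(\omega)|^2\,d\omega\le\frac{CQ\rho^{1-\varepsilon}}{N}. \tag{4.8}$$
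Indeed, split the sum in the statement according to the dyadic size of $\|k\cdot\omega\|$. By (2.1), (4.8) and Cauchy–Schwarz, each of the $O(\log K')$ pieces has norm at most $CK'^{1+\tau/2}(Q\rho^{1-\varepsilon})^{1/2}$. Since $1/\rho\le Q$, this gives the result.

*Scales.* Define
$$R=\lfloor\rho^{-\varepsilon/2}\rfloor,\qquad N_i=\lceil Q\rho\rceil R^i,\qquad r_i=\frac{c_0\rho}{100N_i}.$$
If $N\le4N_0$, then (4.8) follows from Parseval's identity. Otherwise choose $\bar\imath$ with $N_{\bar\imath}\le N/4<N_{\bar\imath+1}$.

Then $\bar\imath$ is bounded, $r_0$ is comparable to $1/Q$, and all the parameters are bounded by fixed powers of $1/\rho$. We call a quantity *negligible* if it is $O(\rho^M)$ for every $M$.

Cover $\Omega$ by $O(r_0^{-n})$ sets of the form $\Omega'=\Omega\cap B(\omega_0,r_0)$, with $\omega_0\in\Omega$, and fix one of them. By (4.7) and the three lines theorem,
$$|g_\omega-g_{\omega_0}|_{2\rho/R}\le3r_0\qquad\forall\omega\in\Omega' . \tag{4.9}$$

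*Removal of the low angular frequencies.* Regard $W$ as a function on phase space. In the normal coordinates $(\vartheta,q)$ of the torus $\omega_0$, it is holomorphic and bounded for $|\operatorname{Im}\vartheta|\le r_0$ and $|q|\le100r_0$. Hence
$$W=\sum_kF_k(q)e^{2\pi ik\cdot\vartheta},\qquad|F_k(q)|\le Ce^{-r_0|k|}.$$
Let $F$ be the part of this sum with $|k|\ge K/8$.

On a torus $\omega\in\Omega'$, the map $\theta\mapsto\vartheta$ has derivative close to $I$. By (4.9), the restriction of $W-F$ to this torus is bounded by $\rho^{-C}e^{\pi K\sigma/2}$ on the strip of width $\sigma=\rho/R$. Since $K\sigma\ge\rho^{-\varepsilon/2}$, its Fourier coefficients with $|k|\ge K$ have a negligible sum. We may thus replace $W$ by $F$.

*The recursive inequality.* Define
$$U_i=\bigcup_{\omega\in\Omega'}\{|y-g_\omega(x)|<r_i\},\qquad I_i=\int_{U_i}\Big|\sum_{0\le t<N_i}F\circ f^t\Big|^2 .$$
By (4.6), $f^t(U_0)\subseteq\{|q|\le10r_0\}$ for $0\le t<N_0$. Parseval's identity in $\vartheta$ then gives $I_0\le CN_0^2r_0^n$. We claim that
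$$I_i\le CR\,I_{i-1}+\text{negligible},\qquad 1\le i\le\bar\imath. \tag{4.10}$$

Choose a maximal $r_i$-separated subset $\{\omega_\nu\}$ of $\Omega'$. In the normal coordinates $(\theta,p)$ of the torus $\omega_\nu$, let $\chi_\nu\ge0$ be a fixed smooth function of $p/r_i$, equal to $1$ for $|p|\le4r_i$ and supported in $|p|\le5r_i$.

The sets $\{\chi_\nu=1\}$ cover $U_i$. For $0\le t\le N_i$, the set $f^t(\operatorname{supp}\chi_\nu)$ lies within vertical distance $11r_i$ of the graph of $g_{\omega_\nu}$. By (4.7), these neighborhoods have bounded overlap, and they are contained in $U_{i-1}$.

Split the sum over $t<N_i$ into $R$ blocks of length $N_{i-1}$, and expand its square against $\sum\chi_\nu$. Equal and adjacent blocks contribute at most $CR\,I_{i-1}$. All remaining terms have the form
$$\int(\chi_\nu\circ f^{-t_1})\,F\,(F\circ f^t),\qquad0\le t_1\le N_i,\quad N_i/R\le t\le N_i . \tag{4.11}$$
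There are polynomially many such terms, so it suffices to prove that each is negligible.

*Almost orthogonality.* The integrand of (4.11) is supported in $|p|\le10r_i$. By (4.6) and Cauchy's estimates, the map
$$p\mapsto(\theta_t-\theta-t\omega)/t$$
is $C^1$-close to the identity on the complex ball $|p|\le50r_i$. We can therefore use the endpoints $\theta_t\in\mathbb T^n$ and $\theta\in\mathbb R^n$ as integration variables.

Keep $\theta_t$ fixed, and let $\theta$ vary in a complex ball of radius $c_0\rho/(100R)\le tr_i$ centered at a point of the support. The momenta at times $-t_1$, $0$ and $t$ remain holomorphic and of size $O(r_i)$. By (4.9), both $q$ and $q_t$ stay in the ball of radius $10r_0$. The Jacobian of the change of variables is holomorphic and of size $O(t^{-n})$.

Insert the expansion of the first factor $F$. Only polynomially many indices $k$ contribute more than a negligible amount. The angle $\vartheta_t$ is fixed, so $F\circ f^t$ depends on $\theta$ only through $q_t$. It is therefore holomorphic and polynomially bounded on the balls above.

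After changing variable from $\theta$ to $\vartheta$, the inner integrals take the form
$$\int e^{2\pi ik\cdot\vartheta}b(\vartheta)\,d\vartheta,\qquad |k|\ge K/8,\qquad|D^Mb|\le C_M\rho^{-C}(R/\rho)^M ,$$
where $b$ has compact support of bounded size and $C$ is independent of $M$. Each integration by parts gains a factor $O(\rho^{\varepsilon/2})$. This proves (4.10).

*Conclusion.* Iterating (4.10) a bounded number of times gives
$$I_{\bar\imath}\le CN_{\bar\imath}N_0r_0^n .$$
If $\|k\cdot\omega\|\le1/N$, then $\big|\sum_{0\le t<N_{\bar\imath}}e^{2\pi itk\cdot\omega}\big|\ge N_{\bar\imath}/2$. Apply Parseval's identity on each torus, and integrate in $\omega$ using the lower bound in (4.7). Up to a negligible term, the contribution of $\Omega'$ to (4.8) is at most
$$CN_{\bar\imath}^{-2}I_{\bar\imath}\le CRN_0r_0^n/N .$$
Summing over the covering proves (4.8). ∎

### 4.7 Proof of Theorem 3.2

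*Choice of the parameters.* Let $\delta=(s-s_*)/10$. Choose $\varepsilon>0$ so small that each loss of the form $Q^{C(n,s)\varepsilon}$ below is at most $Q^\delta$. Choose $\eta_1$ much smaller than $\eta$. Choose $\gamma$ so that the set $\Omega_0$ of Diophantine vectors in $[0,1]^n$ has measure at least $1-\eta/2$.

Next come, in this order, a large constant $C_0$, a large $Q_0$, and a small $\varepsilon_0$. Set
$$Q_{j+1}=Q_j^{1+\varepsilon},\qquad\rho_j=1/Q_j,\qquad\beta_j=Q_j^{-n-1-5\delta}.$$

Let $h_0=\frac12|x'-x|^2$, let $h_{j+1}=h_0+\Pi_{Q_j}V$, and let $W_j=h_{j+1}-h_j$. For small $\varepsilon_0$, Bernstein's inequalities show that $h_j$ satisfies the assumptions of Section 4.5 with $\rho=\rho_j$, and that
$$\|W_m\|_\infty\le Q_m^{-s+\delta},\qquad\|\nabla W_m\|_\infty\le\beta_m . \tag{4.12}$$
Up to constants, the same bounds hold on complex strips of width $2\rho_m$.

For a function $A$ on $\mathbb T^n$, define the seminorm
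$$[A]_\Lambda=\|\nabla\Gamma\|_\infty,\qquad\text{where}\quad\Gamma(\cdot+\omega)-\Gamma=\Pi_\Lambda A-\bar A .$$
By (2.1),
$$[A]_\Lambda\le C\Lambda^{\tau+1}\|A\|_\infty . \tag{4.13}$$

*The inductive statement.* We construct decreasing Borel sets $\Omega_j$ and, for $\omega\in\Omega_j$, $\rho_j$-tori $(X_j,S_j)$ of $h_j$ with graphs $g_j^\omega$. Writing
$$A_{m,j}(\theta)=W_m(X_j(\theta),X_j(\theta+\omega)),$$
we require
$$[A_{m,j}]_{Q_{j+1}}\le C_0^j\beta_m\qquad\forall m\ge j, \tag{4.14}$$
$$|g_j^\omega-g_j^{\omega'}-(\omega-\omega')|\le\Big(C_1\eta_1+\sum_{i<j}Q_i^{-\delta}\Big)|\omega-\omega'|, \tag{4.15}$$
where $C_1$ is the constant of Lemma 4.6. Every operation below is Borel in $\omega$.

For $j=0$, take $X_0=\mathrm{id}$ and $S_0=\omega\cdot\theta$. Then (4.14) follows from (4.13) if $\varepsilon_0$ is small. We now pass from $j$ to $j+1$.

*Exclusion of frequencies.* For each $m\ge j$, apply Proposition 4.7 with $\rho=\rho_j$ and $Q=Q_m$. By (4.12), the function
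$$\sum_{Q_{j+1}\le|k|\le32Q_{j+2}}\frac{|k|\,|\widehat{A}_{m,j}(k)|}{\|k\cdot\omega\|}$$
has norm in $L^2(\Omega_j)$ at most
$$CQ_m^{1+n/2-s+2\delta}=C\beta_mQ_m^{-3\delta}.$$
This is where the value of $s_*$ is needed.

Let $\Omega_{j+1}\subseteq\Omega_j$ be the set on which this function is at most $\beta_m$ for every $m\ge j$. Then
$$|\Omega_j\setminus\Omega_{j+1}|\le C\sum_{m\ge j}Q_m^{-6\delta},$$
and on $\Omega_{j+1}$ we have
$$[A_{m,j}]_{16Q_{j+2}}\le CC_0^j\beta_m\qquad\forall m\ge j. \tag{4.16}$$

*The new torus.* Solve $\Gamma(\cdot+\omega)-\Gamma=A_{j,j}-\bar A_{j,j}$. Since $A_{j,j}$ is bounded on the strip of width $\rho_j$, its frequencies above $Q_{j+1}$ give an exponentially small contribution. Thus (4.14) and Bernstein's inequality imply
$$|\nabla\Gamma|_{4\rho_{j+1}}\le CC_0^j\beta_j .$$

The function
$$h_{j+1}(X_j(\theta),X_j(\theta'))+(S_j+\Gamma)(\theta)-(S_j+\Gamma)(\theta')$$
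is constant on the diagonal. For large $Q_0$, its gradient in $\theta'$ there is bounded, on the strip of width $4\rho_{j+1}$, by
$$CC_0^j\beta_j\le\beta:=Q_j^{-n-1-4\delta}.$$

Lemma 4.5 therefore applies. It produces $X_{j+1}=X_j\circ\Psi$, where
$$|D\Psi-I|_{\rho_{j+1}}\le CQ_j^{-3\delta},\qquad \|\Psi(\cdot+\omega)-\Psi-\omega\|_\infty\le C\beta,\qquad |g_{j+1}^\omega-g_j^\omega|_{\rho_{j+1}/2}\le C\beta . \tag{4.17}$$
The first bounds have an arbitrarily small sum over $j$, so we have obtained a $\rho_{j+1}$-torus.

*Propagation of (4.14).* Fix $m\ge j+1$. By (4.16), we can write
$$A_{m,j}=\text{const}+\Gamma_m(\cdot+\omega)-\Gamma_m+A^{\rm hi},\qquad\|\nabla\Gamma_m\|_\infty\le CC_0^j\beta_m .$$
Here $A^{\rm hi}=O(\beta_m)$ has only frequencies $|k|\ge16Q_{j+2}$. Set $\tilde\Gamma=\Gamma_m\circ\Psi$. Then (4.12) and (4.17) give
$$A_{m,j+1}=\text{const}+\tilde\Gamma(\cdot+\omega)-\tilde\Gamma+A^{\rm hi}\circ\Psi+O(\beta\,C_0^j\beta_m).$$
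We estimate the seminorm $[\cdot]_{Q_{j+2}}$ of each term.

- The coboundary contributes at most $C\|\nabla\tilde\Gamma\|_\infty\le CC_0^j\beta_m$.
- The remainder contributes at most $CC_0^j\beta_m$, by (4.13) and because $Q_{j+2}^{\tau+1}\beta\le1$.
- For $A^{\rm hi}\circ\Psi$, let $|l|\le2Q_{j+2}$. The function $e^{-2\pi il\cdot\Psi^{-1}}\det D\Psi^{-1}$ is holomorphic on the strip of width $\rho_{j+1}/2$. Its Fourier coefficients with $|k|\ge16Q_{j+2}$ are therefore $O(e^{-\rho_{j+1}|k|})$. By a change of variables, the $l$-th coefficient of $A^{\rm hi}\circ\Psi$ is $O(\beta_mQ_j^{-M})$ for every $M$.

The total is at most $CC_0^j\beta_m$, with $C$ independent of $C_0$, $j$ and $m$. Taking $C_0\ge C$ gives (4.14) at step $j+1$.

*Propagation of (4.15).* Suppose first that $|\omega-\omega'|\ge Q_j^{-n-1-2\delta}$. Then (4.17) changes the left-hand side of (4.15) by at most $Q_j^{-\delta}|\omega-\omega'|$. Otherwise
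$$\|g_{j+1}^\omega-g_{j+1}^{\omega'}\|_\infty\le3Q_j^{-n-1-2\delta}\le\rho_{j+1}^{\tau+1+\varepsilon},$$
and Lemma 4.6 applies. The induction is complete.

*Passage to the limit.* For large $Q_0$, the set $\Omega=\bigcap\Omega_j$ has measure at least $1-\eta$. By (4.17), Lemma 4.5 and Cauchy's estimates, $X_j$ and $g_j^\omega$ converge in $C^1$. The limit of $X_j$ is a diffeomorphism.

Since $h_j\to h$ in $C^2$, the limit graphs are invariant and Lagrangian, and the limit of $X_j$ is the required conjugacy. The two inequalities of the theorem follow from (4.17) and (4.15).

Finally, for each $x$ the map $\omega\mapsto g_\omega(x)$ multiplies distances by at least $1-\eta$. Fubini's theorem gives the measure estimate. ∎

## Appendix. Heuristics for the critical exponent

This discussion is not used in the proofs. A harmonic $k$ of amplitude $a$ opens resonance zones of width about $\sqrt a$ around the hyperplanes $k\cdot\omega\in\mathbb Z$. For $|k|\sim Q$, about $Q^{n+1}$ such hyperplanes meet the unit cube.

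To destroy one prescribed torus, it is enough to use the nearest hyperplane, at distance about $Q^{-n-1}$. Its harmonic may have the full amplitude $Q^{-s}$, which leads to $s=2n+2$.

To destroy most tori, Chirikov's overlap rule [5] asks that most of the $Q^n$ harmonics be active together. Parseval's identity then limits their typical amplitude to $Q^{-s-n/2}$. The zones have total measure about $Q^{n+1-s/2-n/4}$, which is of order one exactly when $s=s_*$.

## References

1. S. Aubry, P. Y. Le Daeron, The discrete Frenkel–Kontorova model and its extensions I, *Physica D* 8 (1983).
2. M. Bialy, R. S. MacKay, Symplectic twist maps without conjugate points, *Israel J. Math.* 141 (2004).
3. A. Bounemoura, Positive measure of KAM tori for finitely differentiable Hamiltonians, *J. Éc. polytech. Math.* 7 (2020).
4. C.-Q. Cheng, L. Wang, Destruction of Lagrangian torus for positive definite Hamiltonian systems, *Geom. Funct. Anal.* 23 (2013).
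5. B. V. Chirikov, A universal instability of many-dimensional oscillator systems, *Phys. Rep.* 52 (1979).
6. M. Ghisi, M. Gobbino, Critical counterexamples for linear wave equations with time-dependent propagation speed, arXiv preprint (2019).
7. M. R. Herman, Sur les courbes invariantes par les difféomorphismes de l'anneau, *Astérisque* 103–104 (1983) and 144 (1986).
8. M. R. Herman, Non existence of Lagrangian graphs, preprint (1990).
9. E. Hopf, Closed surfaces without conjugate points, *Proc. Nat. Acad. Sci. USA* 34 (1948).
10. C. E. Koudjinan, A KAM theorem for finitely differentiable Hamiltonian systems, *J. Differential Equations* 269 (2020).
11. R. S. MacKay, J. D. Meiss, J. Stark, Converse KAM theory for symplectic twist maps, *Nonlinearity* 2 (1989).
12. H. L. Montgomery, The analytic principle of the large sieve, *Bull. Amer. Math. Soc.* 84 (1978).
13. J. Moser, On invariant curves of area-preserving mappings of an annulus, *Nachr. Akad. Wiss. Göttingen* (1962).
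14. J. Pöschel, Integrability of Hamiltonian systems on Cantor sets, *Comm. Pure Appl. Math.* 35 (1982).
15. H. Rüssmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, *Lecture Notes in Phys.* 38 (1975).
16. D. Salamon, The Kolmogorov–Arnold–Moser theorem, *Math. Phys. Electron. J.* 10 (2004).
17. D. Salamon, E. Zehnder, KAM theory in configuration space, *Comment. Math. Helv.* 64 (1989).
18. F. Takens, A $C^1$ counterexample to Moser's twist theorem, *Indag. Math.* 33 (1971).
19. Sharp thresholds for global boundedness in the Dieckerhoff–Zehnder equation, arXiv:2612.16416 (2026).
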